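\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{\bf A Nearly Cubic Lower Bound for Estimating the Volume\\
of a Convex Body using Membership Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of membership queries that a randomized algorithm needs in order to
estimate the volume of a convex body in $\R^n$ to relative error $\eps$.
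For well-rounded bodies, the annealing algorithm of Cousins and Vempala uses
$\tilde O(n^3/\eps^2)$ queries, while the lower bound of Rademacher and Vempala is
$\Omega(n^2/\log n)$.
We close this gap up to a factor $n^{o(1)}$: for every $\eps\in[1/n,1/2]$, any algorithm
needs $n^{3-o(1)}/\eps^2$ queries, even on symmetric well-rounded bodies.
In our construction, the constraints that determine the volume are concealed behind a
random polytope, and can only be observed from points of this polytope that have unusually
large norm.
The main step is to prove that finding $J$ such points in well-separated directions takes
$Jn^{2-o(1)}$ queries.
As a corollary, drawing $J\le n^3$ nearly independent uniform samples from a convex body
also takes $Jn^{2-o(1)}$ queries.
\end{abstract}

\section{Introduction}

Estimating the volume of a convex body $K\subseteq\R^n$ is one of the basic problems of
high-dimensional computation, and the source of many of the tools now used for sampling and
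optimization.
In the standard model the body is given by a \emph{membership oracle}, which reports whether
a query point lies in $K$.
Without further information one cannot even find a point of $K$, so one is also given an
inner and an outer ball.
We write $B$ for the Euclidean unit ball.

\begin{definition}\label{def:rounded}
A convex body $K\subseteq\R^n$ is \emph{well-rounded} if $n^{-1/2}B\subseteq K\subseteq B$.
\end{definition}

\noindent
Volume algorithms usually begin by applying an affine map that makes the body essentially
well-rounded, and then estimate the volume of the result.
This leads to the following problem.

\begin{problem}\label{problem1}
Let $K$ be a well-rounded convex body given by a membership oracle, and let $\eps>0$.
How many queries does a randomized algorithm need in order to output, with probability at
least $2/3$, a number between $(1-\eps)\vol(K)$ and $(1+\eps)\vol(K)$?
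\end{problem}

\noindent
Deterministic algorithms need exponentially many queries to estimate volume
\cite{Elekes,BF}.
The first randomized polynomial time algorithm was given by \cite{DFK}, and used about
$n^{23}$ queries.
After a long sequence of improvements, including \cite{AK,LS,KLS}, the exponent was brought
down to $4$ by \cite{LV} using simulated annealing.

In \cite{CV}, the annealing is carried out with Gaussian densities and an accelerated
cooling schedule.
This solves Problem \ref{problem1} with $\tilde O(n^3/\eps^2)$ queries, where $\tilde O$
hides logarithmic factors.
A body that is not well-rounded can first be rounded with $\tilde O(n^{3.5})$ further
queries, by the algorithm of \cite{JLLV} combined with the isoperimetric bound of \cite{KL}.

Lower bounds for randomized algorithms were studied by \cite{RV}.
They show that $\Omega(n^2/\log n)$ queries are needed to estimate the volume to a small
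constant relative error, and to our knowledge this is the best previous lower bound in terms
of the dimension.
Their hard instances are parallelepipeds $\{x:\|Ax\|_\infty\le1\}$.
Whether the true exponent is $2$ or something larger was left open.

The difficulty in going past $n^2$ is that a parallelepiped is described by $n^2$ numbers,
and can be learned outright with $\tilde O(n^2)$ queries.
A harder family must have many more parameters, but this is not enough.
If a statistic of the body determines $\vol(K)^{1/n}$, and a noisy observation of it costs a
few queries, then about $n^2$ observations again give the volume.
One has to make every observation expensive, however many have already been made.

\subsection{Our contributions}

Our main result is that the algorithm of \cite{CV} is optimal for Problem \ref{problem1},
simultaneously in $n$ and $\eps$, up to a factor $n^{o(1)}$.

\begin{theorem}\label{thm:informal}
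{\bf [Informal; the formal statement is in Section \ref{sec:theorem}]}
For every $\eps\in[1/n,1/2]$, a randomized algorithm for Problem \ref{problem1} must make
$n^{3-o(1)}/\eps^2$ membership queries, even if $K$ is promised to be origin-symmetric.
\end{theorem}

\noindent
The bound extends to coarse estimates: approximating the volume within a factor $e^{\Delta}$
takes $(n^2+n^3/\Delta^2)\,n^{-o(1)}$ queries for all $\Delta$ up to $n/\log^6n$.
The proof also shows that the cost of sampling cannot be amortized below $n^{2-o(1)}$ queries
per point, even over $n^3$ points (Theorem \ref{thm:sampling}).

The factor that we lose is $\exp(O(\log^{3/4}n))$.
We do not know whether it can be made polylogarithmic.
For bodies that are not well-rounded, Theorem \ref{thm:informal} matches the upper bound of
\cite{JLLV} when $1/n\le\eps\le n^{-1/4}$.
We make no claim about the cost of rounding.

\subsection{On the model of computation}

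Only membership queries are counted.
The algorithm may query arbitrary real points, choose them adaptively, and compute without
limit between queries.
It may also know the distribution from which the body is drawn.
Our result concerns classical membership queries, and is not a lower bound for separation
oracles or for quantum algorithms.

\subsection{Short summary of techniques}

We intersect the ball with two independent families of random constraints.
The first is a random polytope with Gaussian normals, of the kind introduced by
\cite{Nazarov} and used for property testing lower bounds by \cite{CDNSW}.
The second is a Poisson family of cuts, whose intensity controls the volume.
Poisson cuts were used by \cite{Eldan} to show that polynomially many random points do not
determine the volume of a convex body.
In our construction the polytope acts as a mask: the cuts can be observed only from points
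of the polytope that are close to the unit sphere.

To show that such points are hard to find, we let the oracle name a violated constraint, as
in \cite{RV}, so that the normals remain independent conditionally on the answers.
We then run a martingale argument that would work if the points were fixed in advance.
To pass to points chosen by the algorithm, we perturb them by Gaussian noise and change
measure.
This last idea comes from the PAC-Bayesian analysis of linear classifiers
\cite{McAllester,LST}.

\subsection{Organization of the rest of the paper}

Section \ref{sec:overview} is an informal outline of the argument.
Section \ref{sec:preliminaries} collects notation and standard facts.
The construction and the formal statements are in Section \ref{sec:contribution}, and the
proofs are in Section \ref{sec:proofs}.

\section{Overview of Our Contributions}\label{sec:overview}

In this section we ignore factors of $n^{o(1)}$ and take $\eps$ to be a constant.

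\paragraph{Reducing to a testing problem.}
Remove from the ball a Poisson family of small caps, in such a way that a point of the sphere
lies in about $\theta n$ of them on average.
The volume that remains is sharply concentrated around $e^{-\theta n}\vol(B)$.
A volume algorithm can therefore distinguish $\theta=1$ from $\theta=1+1/n$.
To detect so small a change of intensity, it has to inspect a region that contains about
$n^2$ points of the Poisson process.

\paragraph{Masking the cuts.}
We now intersect with $M$ random slabs $|\ip{a_j}{x}|\lesssim\tau$, of which a fixed unit
vector violates about $n$.
Call a point \emph{deep} if it lies in all the slabs and has norm close to $1$.
We shape the cuts so that they are invisible from points that are not deep.
We also arrange that all the queries in one small angular neighborhood inspect a region with
only about $n$ cuts.
The algorithm must then find deep points in about $n$ separated directions.
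It remains to show that each direction costs $n^2$ queries.

\paragraph{Heavy and light slabs.}
A fixed unit vector is deep with probability about $e^{-n}$, so counting transcripts only
gives a cost of $n$ queries per direction.
The missing factor of $n$ comes from the amount that must be learned about individual slabs.
Let $S_j$ be the set of values of $a_j$ that are consistent with the answers.
Call $j$ \emph{heavy} if the Gaussian measure of $S_j$ is less than $e^{-D}$, where $D$ is
slightly smaller than $n$.
With $N$ queries one can create only about $N/D$ heavy indices.
We show that $J$ separated deep points require about $Jn$ of them.

\paragraph{A test function.}
Suppose for a moment that the directions $u_1,\dots,u_J$ were fixed in advance.
Take a function $F\le1$ that is nonpositive on all normals compatible with these directions,
and has Gaussian mean about $Jn/M$.
The conditional expectations of $F(a_j)$ are martingales.
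They start with total value about $Jn$, and they all end at or below zero if the $u_i$ are
found to be deep.
This has probability at most about $e^{-Jn}$, even if we excuse a number of indices that is
small compared with $Jn$.

\paragraph{Paying for adaptivity.}
A union bound over all choices of directions costs too much.
Instead we build $F$ from the densities of shifted Gaussians.
The measure that such a Gaussian gives to a set of measure $e^{-D}$ barely changes if we
perturb the shift by noise of variance about $1/D$ in \emph{every} coordinate, and reduce the
covariance by the same amount.
The perturbation is large enough that pure noise, chosen without reference to the algorithm,
can stand in for $u_1,\dots,u_J$ with probability about $e^{-JD}$.
Since $D$ is smaller than $n$, the martingale bound absorbs this loss.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Notation}

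We write $\ell=\log n$ for the natural logarithm of $n$, and we assume throughout that $n$
exceeds a sufficiently large absolute constant.
The Euclidean norm is $|\cdot|$, and $\gamma$ is the standard Gaussian measure on $\R^n$.
For a standard normal variable $g$, let $\Psi(t)=\P(|g|>t)$.
The \emph{direction} of a nonzero point $x$ is $x/|x|$.
Unit vectors are \emph{$\eta$-separated} if their pairwise distances are at least $\eta$.

\subsection{Standard estimates}

We have $e^{-t^2/2}/(3t)\le\Psi(t)\le e^{-t^2/2}$ for $t\ge1$.
In the same range $t\le-\Psi'(t)/\Psi(t)\le2t$, and integrating gives
\begin{equation}\label{eq:tail}
e^{-(t_1^2-t_0^2)}\ \le\ \frac{\Psi(t_1)}{\Psi(t_0)}\ \le\ e^{-(t_1^2-t_0^2)/2}
\qquad\forall\ 1\le t_0\le t_1 .
\end{equation}
We use Gaussian concentration \cite{Ledoux} in the following form.
If $f$ is $\omega$-Lipschitz and $Z\sim\gamma$, then
\begin{equation}\label{eq:conc}
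0\le\log\E e^{f(Z)}-\E f(Z)\le\frac{\omega^2}{2},
\qquad
\P\big(|f(Z)-\E f(Z)|>t\big)\le2e^{-t^2/(2\omega^2)} .
\end{equation}
We also use that $\P(|Z|>2\sqrt n)\le e^{-n/2}$, and that a uniformly random unit vector $u$
satisfies
\begin{equation}\label{eq:cap}
\P\big(|\ip{u}{u'}|>1/2\big)\le2e^{-n/8}
\end{equation}
for every fixed unit vector $u'$.
Finally, for $\delta,\lambda\ge0$ the relative entropy between Poisson laws satisfies
\begin{equation}\label{eq:kl}
\mathrm{KL}\big(\mathrm{Poi}((1+\delta)\lambda)\,\|\,\mathrm{Poi}(\lambda)\big)
=\lambda\big((1+\delta)\log(1+\delta)-\delta\big)\le\lambda\delta^2 .
\end{equation}

\section{Our Contribution}\label{sec:contribution}

\subsection{Our Construction}\label{sec:construction}

We fix the parameters
\[
k=\frac{n}{\ell^5},\qquad r=1-\frac1{\ell^2},\qquad \eta=\ell^{-1/4},\qquad
\tau=10\,\ell^{3/4},\qquad s=6\sqrt\ell,\qquad
M=\Big\lceil\frac{k}{\Psi(\tau)}\Big\rceil .
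\]
Note that $s\le r\tau$ and $\log(M+1)\le\ell^2$.
By Equation \eqref{eq:tail},
\begin{equation}\label{eq:intensity}
M\,\Psi(r\tau)\le e^{2\tau^2/\ell^2}(k+1)\le2k .
\end{equation}

\begin{definition}\label{def:body}{\bf (The random body $K_\theta$)}
Let $\theta\in[1,2]$.
\begin{itemize}
\item Let $a_1,\dots,a_M$ be independent with law $\gamma$. The \emph{mask} is
\[
P=\{x\in\R^n:\ |\ip{a_j}{x}|\le r\tau\ \text{ for all }j\}.
\]
\item Let $\mu=\frac{k}{\Psi(s)}\gamma$. Independently of the mask, let $\mathcal C$ be a
Poisson process on $\R^n$ with intensity $\theta\mu$, and set
\[
Q=\{x\in B:\ |\ip{c}{x}|+\ell^3|x|\le s+\ell^3\ \text{ for all }c\in\mathcal C\}.
\]
\end{itemize}
We define $K_\theta=P\cap Q$.
\end{definition}

\noindent
Each constraint bounds a seminorm, so $K_\theta$ is an origin-symmetric convex body.
For $x\in B$ let
\[
H_x=\{c\in\R^n:\ |\ip cx|>s+\ell^3(1-|x|)\}.
\]
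Then $x\in Q$ if and only if $\mathcal C\cap H_x=\emptyset$.
We have $H_0=\emptyset$, and for $x\neq0$ with direction $u$,
\begin{equation}\label{eq:Hx}
H_x=\{c:|\ip cu|>t(x)\},\qquad\text{where}\quad
t(x)=\frac{s+\ell^3(1-|x|)}{|x|}\ge s .
\end{equation}
In particular $\mu(H_x)\le k$.
We call a point $x$ \emph{deep} if $x\in P$ and $|x|\ge r$.
The direction $u$ of a deep point satisfies $|\ip{a_j}u|\le\tau$ for all $j$.

\subsection{Statement of Our Main Theorem}\label{sec:theorem}

\begin{theorem}\label{thm:main}{\bf (Main Theorem: Query lower bound for volume)}
There is an absolute constant $C$ such that the following holds for all sufficiently large
$n$ and all $\Delta\in[1/n,\ n/\log^6n]$.
Suppose that a randomized algorithm makes at most $N$ membership queries and that, for every
origin-symmetric well-rounded convex body $K\subseteq\R^n$, its output $\hat v$ satisfies
\[
e^{-\Delta}\vol(K)\le\hat v\le e^{\Delta}\vol(K)
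\]
with probability at least $2/3$. Then
\[
N\ \ge\ \Big(n^2+\frac{n^3}{\Delta^2}\Big)\exp\big(-C\log^{3/4}n\big).
\]
\end{theorem}

\noindent
Theorem \ref{thm:informal} is the case $\Delta=2\eps$.

\begin{theorem}\label{thm:sampling}{\bf (Query lower bound for many samples)}
There is an absolute constant $C$ such that the following holds for all sufficiently large
$n$ and all integers $1\le J\le n^3$.
Suppose that a randomized algorithm makes at most $N$ membership queries and that, for every
origin-symmetric well-rounded convex body $K\subseteq\R^n$, it outputs $J$ points whose joint
law is within total variation distance $1/2$ of that of $J$ independent uniform points of $K$.
Then $N\ge Jn^2\exp(-C\log^{3/4}n)$.
\end{theorem}

\noindent
Both theorems are proved in Section \ref{sec:mainproof}.

\section{Proofs}\label{sec:proofs}

\subsection{Bounding the volume of the random body}

We first show that the volume of $K_\theta$ reveals $\theta$.
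Let $Z_\theta=\E\vol(K_\theta)$.

\begin{lemma}\label{lemma:volume}{\bf (Volume of $K_\theta$)}
For all $\theta\in[1,2]$ and $\delta\in[0,1]$:
\begin{enumerate}
\item $Z_\theta\ge e^{-6k}\vol(B)$.
\item $Z_{1+\delta}\le e^{-k\delta/2}Z_1$.
\item With probability at least $1-3/n$, the body $K_\theta$ is well-rounded and
$|\v ol(K_\theta)/Z_\theta-1|\le n^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in B$ let $p(x)=\P(|\ip{a_1}x|>r\tau)\le\Psi(r\tau)$, and let
\[
w_\theta(x)=\P(x\in K_\theta)=(1-p(x))^M e^{-\theta\mu(H_x)} .
\]
By Equation \eqref{eq:intensity}, $w_\theta(x)\ge e^{-4k}e^{-2k}$.
Since $Z_\theta=\int_Bw_\theta$, this proves part 1.

For part 2, note that $-\frac{d}{d\theta}\log Z_\theta$ is the mean of $\mu(H_x)$ under the
probability density $w_\theta/Z_\theta$.
By part 1, this density gives the set $\{|x|<1-\ell^{-4}\}$ mass at most
$e^{6k-n/\ell^4}=o(1)$.
Outside this set we have $t(x)\le s+2/\ell$, and so $t(x)^2-s^2=o(1)$.
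Equation \eqref{eq:tail} then gives $\mu(H_x)\ge(1-o(1))k$.
Hence $-\frac{d}{d\theta}\log Z_\theta\ge k/2$ on $[1,2]$, which proves part 2.

For part 3 we bound the second moment.
Let $x,x'\in B$ have directions $u,u'$ with $|\ip u{u'}|\le1/2$, and let $t\ge s$.
If $|\ip au|>t$ and $|\ip a{u'}|>t$, then $|\ip a{u\pm u'}|>2t$ for one choice of sign.
Since $|u\pm u'|\le\sqrt3$, the set of such $a$ has Gaussian measure at most
\[
2\Psi(2t/\sqrt3)\le2e^{-t^2/6}\Psi(t)\le2n^{-6}\Psi(t).
\]
Taking $t=s$ gives $\mu(H_x\cap H_{x'})\le2kn^{-6}$.
Taking $t=r\tau$ shows that the probability $q$ that the first slab excludes both $x$ and
$x'$ satisfies $Mq\le4kn^{-6}$.
As $(1-p(x))(1-p(x'))\ge1/2$, we get
\begin{align*}
\frac{\P(x,x'\in K_\theta)}{w_\theta(x)w_\theta(x')}
&=\Big(\frac{1-p(x)-p(x')+q}{(1-p(x))(1-p(x'))}\Big)^M e^{\theta\mu(H_x\cap H_{x'})}\\
&\le\exp\big(2Mq+4kn^{-6}\big)\ \le\ 1+n^{-5}.
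\end{align*}
By Equation \eqref{eq:cap}, the remaining pairs $(x,x')$ have Lebesgue measure at most
$2e^{-n/8}\vol(B)^2$.
Using part 1,
\[
\frac{\E\vol(K_\theta)^2}{Z_\theta^2}\le1+n^{-5}+2e^{12k-n/8}\le1+2n^{-5}.
\]
By Chebyshev's inequality, the volume estimate in part 3 fails with probability at most $2/n$.

Finally, the expected number of vectors among the $a_j$ and the points of $\mathcal C$ that
have norm greater than $2\sqrt n$ is at most $(M+2k/\Psi(s))e^{-n/2}\le1/n$.
If there are none, then every $x$ with $|x|\le n^{-1/2}$ has inner product at most $2$ in
absolute value with each of these vectors, and so lies in $K_\theta$.
\end{proof}

\subsection{Stability of Gaussian measures under a random shift}

The next lemma lets us perturb the mean of a Gaussian by a very long random vector.
It holds for arbitrary measurable sets and does not involve the dimension.
The gradient bound in its proof is the usual Gaussian level-one inequality.

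\begin{lemma}\label{lemma:stability}{\bf (Stability under a random shift)}
Let $A\ge1$ and $\kappa>0$ satisfy $\kappa^2A\le1/16$.
Fix $w\in\R^n$ and a measurable set $S\subseteq\R^n$.
Let $\gamma_w=N(w,I)$, and let $\nu=N(w+\kappa Z,(1-\kappa^2)I)$ with $Z\sim\gamma$.
Then with probability at least $1-2\exp(-1/(32\kappa^2A))$ over $Z$,
\[
\tfrac12\gamma_w(S)-e^{-A}\ \le\ \nu(S)\ \le\ 2\gamma_w(S)+2e^{-A}.
\]
\end{lemma}

\begin{proof}
Let $\phi=\max(\mathbf 1_S,e^{-A})$ and $\rho=\sqrt{1-\kappa^2}$, and define
\[
G(z)=\int\phi(w+\kappa z+\rho g)\,d\gamma(g)\ \in\ [e^{-A},1].
\]
Then $G(Z)=\int\phi\,d\nu$ and $\E G(Z)=\int\phi\,d\gamma_w$.
Differentiating the Gaussian density gives $\nabla\log G(z)=(\kappa/\rho)\,v$, where $v$ is
the mean of the probability measure $\pi$ that has density $\phi(w+\kappa z+\rho g)/G(z)$
with respect to $d\gamma(g)$.
This density is at most $e^A$, so by Jensen's inequality
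\[
e^{|v|^2}\le\int e^{\ip vg}\,d\pi(g)\le e^{A+|v|^2/2}.
\]
Hence $|v|^2\le2A$, and $\log G$ is $\omega$-Lipschitz with $\omega=2\kappa\sqrt A\le1/2$.
Apply Equation \eqref{eq:conc} to $\log G$ with $t=1/2$.
With the stated probability,
\[
|\log G(Z)-\log\E G(Z)|\le\tfrac12+\tfrac18<\log2 .
\]
The lemma follows because $\mathbf 1_S\le\phi\le\mathbf 1_S+e^{-A}$.
\end{proof}

\subsection{Constructing the test function}

Fix an integer $1\le J\le n^3$, and let $e_1,\dots,e_J$ be the standard basis of $\R^J$. Set
\[
\beta=\tau+4,\qquad b=\tfrac18e^{-\beta^2/2-4\beta}.
\]
We define a finite set $\mathcal A\subseteq\R^J$ and coefficients
$(c_\alpha)_{\alpha\in\mathcal A}$ by
\[
c_{\beta e_i}=4b,\qquad c_{(\beta+1)e_i}=c_{(\beta-1)e_i}=-b,\qquad
c_{\beta(e_i+e_{i'})/2}=-\frac bJ\quad(i<i').
\]
Then $|\mathcal A|\le4J^2$, and $|\alpha|\le\beta+1$ for all $\alpha\in\mathcal A$.
Since $b\le n^{-4}$, we also have
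\begin{equation}\label{eq:coeff}
bJ\ \le\ \sum_{\alpha}c_\alpha\ \le\ \sum_\alpha|c_\alpha|\ \le\ 7bJ\ \le\ \tfrac12 .
\end{equation}
In the next lemma the positive coefficients are doubled and the negative ones are halved.
This leaves room for the errors in Lemma \ref{lemma:stability}.

\begin{lemma}\label{lemma:test}{\bf (The test function)}
Let $U\in\R^{n\times J}$ have $\eta$-separated unit columns $u_1,\dots,u_J$.
Let $f_\alpha$ be the density of $N(U\alpha,I)$ with respect to $\gamma$, and let
\[
F=\sum_{\alpha:\,c_\alpha>0}2c_\alpha f_\alpha+\sum_{\alpha:\,c_\alpha<0}\tfrac12c_\alpha f_\alpha .
\]
Then $F\le1$ everywhere. Moreover, $F(a)\le0$ whenever $\ip a{u_i}\le\tau$ for all $i$.
\end{lemma}

\begin{proof}
Fix $a$, and write $t_i=\ip a{u_i}-\beta$ and $y_i=e^{\beta t_i/2}$.
From $f_\alpha(a)=\exp(\ip a{U\alpha}-|U\alpha|^2/2)$ we get
\[
f_{\beta e_i}(a)=e^{\beta^2/2}y_i^2,\qquad
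f_{(\beta\pm1)e_i}(a)=e^{\beta^2/2}y_i^2\,e^{\pm t_i-1/2}.
\]
For $i\ne i'$ we have $|(u_i+u_{i'})/2|^2\le1-\eta^2/4$.
Also $e^{\beta^2\eta^2/8}\ge n^{12}\ge16J$. Therefore
\[
f_{\beta(e_i+e_{i'})/2}(a)\ge e^{\beta^2/2}e^{\beta^2\eta^2/8}\,y_iy_{i'}
\ge16J\,e^{\beta^2/2}\,y_iy_{i'} .
\]
Substituting these into the definition of $F$ gives
\begin{equation}\label{eq:F}
F(a)\le b\,e^{\beta^2/2}\Big[\sum_iy_i^2\big(8-e^{-1/2}\cosh t_i\big)
-8\sum_{i<i'}y_iy_{i'}\Big].
\end{equation}
Let $I=\{i:|t_i|<4\}$.
Since $e^{-1/2}\cosh4>8$, the terms of the first sum with $i\notin I$ are negative.
If $\ip a{u_i}\le\tau$ for all $i$, then $I$ is empty, and whenever $I$ is empty we have
$F(a)\le0$.

If $I$ is not empty, choose $i^\star\in I$ with $y_{i^\star}$ largest.
For every other $i\in I$, the term $8y_i^2$ is cancelled by the term $-8y_iy_{i^\star}$.
The bracket in Equation \eqref{eq:F} is therefore at most $8y_{i^\star}^2\le8e^{4\beta}$,
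and $F(a)\le1$ by the choice of $b$.
\end{proof}

\subsection{Bounding the number of deep points}

In this section we prove the main technical result.

\begin{proposition}\label{prop:deep}{\bf (Each deep direction costs $n^{2-o(1)}$ queries)}
Let $1\le J\le n^3$ and $N\le Jn^2e^{-163\ell^{3/4}}$.
Consider any deterministic algorithm that makes at most $N$ membership queries to $P$.
The probability that its queries include $J$ deep points with $\eta$-separated directions is
at most $1/n$.
\end{proposition}

\noindent
We set up the argument and prove three lemmas.
The proposition is deduced from them at the end of the section.
We use the parameters
\[
m=ne^{-81\ell^{3/4}},\qquad \sigma^2=\frac8m,\qquad D=\frac{m}{8\ell^4},\qquad h=\frac{mJ}8 .
\]
Both $m$ and $D$ are $n^{1-o(1)}$.
Since $\Psi(\tau)\le e^{-\tau^2/2}$, we have
\begin{equation}\label{eq:Mb}
Mb\ \ge\ \tfrac18k\,e^{-8\tau-24}\ \ge\ m,
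\qquad\text{and also}\qquad N\le\min\Big(\frac{m^2J}{\ell^7},\ n^5\Big).
\end{equation}

\paragraph{Transcripts.}
We answer a query $x$ by asking, for $j=1,2,\dots,M$ in turn, the \emph{question}
``is $|\ip{a_j}x|\le r\tau$?'', and stopping at the first negative answer.
The \emph{transcript} is the list of all questions and answers.
It contains at most $NM$ questions.
Each query has at most $M+1$ outcomes, so there are at most $(M+1)^N$ transcripts.

At any time, let $S_j\subseteq\R^n$ be the set of values of $a_j$ that are consistent with
the answers so far.
A question about $a_j$ splits $S_j$ into two \emph{parts}, and $S_j$ is replaced by one of
them.
The event that a given initial segment of the transcript occurs is the product set
$S_1\times\dots\times S_M$.
Hence, conditionally on this segment, $a_j$ has law $\gamma$ conditioned on $S_j$.
We ignore transcripts of probability zero.

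We call $j$ \emph{heavy} if $\gamma(S_j)<e^{-D}$, and \emph{light} otherwise.
A heavy index stays heavy.
Let $\mathcal E$ be the event that at most $h$ indices are heavy at the end.
Let $\mathcal D$ be the event in Proposition \ref{prop:deep}.
Both events are determined by the transcript.

\begin{lemma}\label{lemma:heavy}{\bf (Few indices become heavy)}
$\P(\mathcal E^c)\le e^{-hD/2}$.
\end{lemma}

\begin{proof}
The probability of a transcript is $\prod_j\gamma(S_j)$, evaluated at the final sets.
Outside $\mathcal E$ this is at most $e^{-hD}$, and so $\P(\mathcal E^c)\le(M+1)^Ne^{-hD}$.
By Equation \eqref{eq:Mb},
\[
N\log(M+1)\le\frac{m^2J}{\ell^5}\le\frac{m^2J}{128\,\ell^4}=\frac{hD}2 . \qedhere
\]
\end{proof}

\paragraph{Witnesses.}
For an arbitrary matrix $V\in\R^{n\times J}$, define a signed measure on $\R^n$ by
\[
\nu_V=\sum_{\alpha\in\mathcal A}c_\alpha\,\nu_{V,\alpha},\qquad
\nu_{V,\alpha}=N\big(V\alpha,\ (1-\sigma^2|\alpha|^2)I\big).
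\]
Its total mass is $\sum_\alpha c_\alpha$, regardless of $V$.

\begin{definition}\label{def:witness}{\bf (Witness)}
A matrix $V$ is a \emph{witness} for a transcript if
\begin{enumerate}
\item[(W1)] $\nu_V(S)\le\gamma(S)+e^{-3D}$ for both parts $S$ of every question in the
transcript, and
\item[(W2)] $\nu_V(S_j)\le e^{-3D}$ for each of the final sets $S_1,\dots,S_M$.
\end{enumerate}
\end{definition}

\noindent
We show that a fixed matrix is very unlikely to be a witness, while every transcript in
$\mathcal D$ has many witnesses.

\begin{lemma}\label{lemma:fixed}{\bf (A fixed matrix is rarely a witness)}
For every fixed $V\in\R^{n\times J}$,
\[
\P\big(\mathcal E\text{ holds and }V\text{ is a witness}\big)\le2^{h+2}e^{-mJ/2}.
\]
\end{lemma}

\begin{proof}
At each time define $Y_j\in[0,1]$ by
\[
Y_j=\begin{cases}
\min\Big\{1,\ \max\Big\{0,\ \dfrac{\nu_V(S_j)}{\gamma(S_j)}\Big\}\Big\}&\text{if $j$ is light,}\\[2mm]
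1&\text{if $j$ is heavy.}
\end{cases}
\]
Let $W=\prod_{j=1}^M(1-Y_j/2)$ as long as every question asked so far satisfies (W1), and
let $W=0$ afterwards.
Whether a question satisfies (W1) is determined before it is answered.
Put $\zeta=2e^{-2D}$.
We claim that each question multiplies $W$ by at most $1+\zeta$ in conditional expectation.

This is clear if $W=0$, if the question violates (W1), or if it concerns a heavy index.
Otherwise the question splits a set $S_j$ with $\gamma(S_j)\ge e^{-D}$ into parts $S'$ and
$S''$, and only $Y_j$ changes.
Let $Y'$ be its new value if the answer is $S'$.
Whether or not $j$ becomes heavy, (W1) gives
\[
\gamma(S')\,Y'\ \ge\ \min\{\gamma(S'),\nu_V(S')\}\ \ge\ \nu_V(S')-e^{-3D}.
\]
The same holds for $S''$.
Adding the two inequalities and dividing by $\gamma(S_j)$, we see that the conditional
expectation of the new value of $Y_j$ is at least $\nu_V(S_j)/\gamma(S_j)-\zeta$.
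It is also nonnegative, so it is at least $Y_j-\zeta$.
The claim follows, because $1-Y_j/2\ge1/2$ implies
\[
1-\frac{Y_j-\zeta}{2}\le(1+\zeta)\Big(1-\frac{Y_j}2\Big).
\]

Initially $Y_j=\sum_\alpha c_\alpha\ge bJ$ for all $j$, by Equation \eqref{eq:coeff}.
Hence $W$ starts at a value of at most $e^{-MbJ/2}\le e^{-mJ/2}$.
Since $NM\zeta=o(1)$, the final value of $W$ satisfies
\[
\E W\le(1+\zeta)^{NM}e^{-mJ/2}\le2e^{-mJ/2}.
\]
Now suppose that $\mathcal E$ holds and $V$ is a witness.
By (W2), each index that is light at the end has $Y_j\le e^{-2D}$.
The final value of $W$ is then at least $2^{-h}(1-e^{-2D})^M\ge2^{-h-1}$.
Markov's inequality completes the proof.
\end{proof}

\noindent
Let $\pi_0$ be the law of $\sigma Z$, where $Z$ is an $n\times J$ matrix with independent
standard normal entries.

\begin{lemma}\label{lemma:many}{\bf (A successful transcript has many witnesses)}
For every transcript in $\mathcal D$, the set $\mathcal W$ of its witnesses satisfies
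$\pi_0(\mathcal W)\ge\frac14e^{-mJ/8}$.
\end{lemma}

\begin{proof}
Fix the transcript.
Let the columns $u_1,\dots,u_J$ of $U$ be the $\eta$-separated directions of $J$ deep queries.
Each of these queries received a positive answer to all $M$ questions.
Hence every final set satisfies
\begin{equation}\label{eq:final}
S_j\subseteq\{a:\ \ip a{u_i}\le\tau\ \text{ for all }i\},
\end{equation}
and every final set is a part of some question.

Let $V=U+\sigma Z$.
For $\alpha\in\mathcal A$, the vector $V\alpha$ equals $U\alpha$ plus $\sigma|\alpha|$ times
a standard Gaussian vector.
We apply Lemma \ref{lemma:stability} with $w=U\alpha$, $\kappa=\sigma|\alpha|$ and $A=3D$,
for each $\alpha$ and each part $S$ of each question.
Here
\[
32\kappa^2A\le\frac{96(\beta+1)^2}{\ell^4}\le\frac{10^4}{\ell^{5/2}},
\]
and the number of pairs $(\alpha,S)$ is at most $8J^2NM\le e^{2\ell^2}$.
By a union bound, with probability at least $1/2$ the conclusion of the lemma holds for all
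pairs.
In that case we use the upper bound when $c_\alpha>0$ and the lower bound when $c_\alpha<0$.
With $F$ as in Lemma \ref{lemma:test}, this gives, for every part $S$,
\[
\nu_V(S)\ \le\ \int_SF\,d\gamma+2e^{-3D}\sum_\alpha|c_\alpha|
\ \le\ \int_SF\,d\gamma+e^{-3D}.
\]
Now $F\le1$ implies (W1).
By Equation \eqref{eq:final} we have $F\le0$ on the final sets, which implies (W2).

Thus the law $\pi_U$ of $U+\sigma Z$ satisfies $\pi_U(\mathcal W)\ge1/2$.
The squared Frobenius norm of $U$ is $J$, so by the Cauchy--Schwarz inequality
\[
\frac14\le\pi_U(\mathcal W)^2
\le\pi_0(\mathcal W)\int\Big(\frac{d\pi_U}{d\pi_0}\Big)^2d\pi_0
=\pi_0(\mathcal W)\,e^{J/\sigma^2}
=\pi_0(\mathcal W)\,e^{mJ/8}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deep}]
Draw $V$ from $\pi_0$, independently of the mask.
Conditioning on the transcript and using Lemma \ref{lemma:many}, and then conditioning on $V$
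and using Lemma \ref{lemma:fixed}, we get
\[
\tfrac14e^{-mJ/8}\;\P(\mathcal D\cap\mathcal E)
\ \le\ \P\big(\mathcal E\text{ holds and }V\text{ is a witness}\big)
\ \le\ 2^{h+2}e^{-mJ/2}.
\]
Since $h=mJ/8$, this gives $\P(\mathcal D\cap\mathcal E)\le16e^{-mJ/4}$.
Together with Lemma \ref{lemma:heavy}, we conclude that
$\P(\mathcal D)\le16e^{-mJ/4}+e^{-hD/2}\le1/n$.
\end{proof}

\subsection{Bounding the exposed part of the Poisson process}

A query $x\in P\cap B$ depends on $\mathcal C$ only through $\mathcal C\cap H_x$.
We bound the total intensity of these regions in terms of the number of directions in which
the queries come close to the sphere.

\begin{lemma}\label{lemma:exposure}{\bf (Exposed intensity)}
Let $X\subseteq B$ have at most $n^5$ points, and let $J'\ge0$.
Suppose that there are $J'$ unit vectors such that the direction of every $x\in X$ with
$|x|\ge r$ is within distance $\eta$ of one of them. Then
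\[
\mu\Big(\bigcup_{x\in X}H_x\Big)\le J'k\,e^{144\ell^{3/4}}+n^{-4}.
\]
\end{lemma}

\begin{proof}
If $0<|x|<r$, then $t(x)\ge\ell$.
Equation \eqref{eq:tail} gives $\mu(H_x)\le ke^{-(\ell^2-s^2)/2}\le n^{-9}$.

If $|x|\ge r$, let $u$ be its direction, and let $u_0$ be one of the given vectors with
$|u-u_0|\le\eta$.
By Equation \eqref{eq:Hx},
\[
H_x\subseteq\{c:|\ip c{u_0}|>(1-2\eta)s\}\ \cup\ \{c:|\ip c{u-u_0}|>2\eta s\}.
\]
The first set depends only on $u_0$.
By Equation \eqref{eq:tail}, its $\mu$-measure is at most
$ke^{4\eta s^2}=ke^{144\ell^{3/4}}$.
The second set has $\mu$-measure at most $k\Psi(2s)/\Psi(s)\le ke^{-3s^2/2}\le n^{-9}$.
Summing over the $J'$ vectors and over the points of $X$ proves the lemma.
\end{proof}

\subsection{Proof of Main Results (Theorems \ref{thm:main} and \ref{thm:sampling})}
\label{sec:mainproof}

In both proofs we run the algorithm on $K_\theta$, stopping it after $N$ queries with an
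arbitrary output if necessary.
If we condition on $\mathcal C$ and on the algorithm's random seed, then a query to
$K_\theta$ can be answered by making the same query to $P$.
Proposition \ref{prop:deep} therefore applies to the queries of the algorithm.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set
\[
\delta=\frac{8\Delta}{k},\qquad
J=\Big\lceil\frac{k\,e^{-144\ell^{3/4}}}{10^4\,\Delta^2}\Big\rceil .
\]
The range of $\Delta$ ensures that $\delta\le1$ and $1\le J\le n^3$.
We assume that
\begin{equation}\label{eq:assume}
N\le Jn^2e^{-163\ell^{3/4}}
\end{equation}
and derive a contradiction.
We write $\P_\theta$ for probabilities when the input is $K_\theta$.

\paragraph{The algorithm distinguishes the two intensities.}
By Lemma \ref{lemma:volume}, $Z_{1+\delta}\le e^{-4\Delta}Z_1$.
By the same lemma, with probability at least $1-3/n$ the body $K_\theta$ is well-rounded and
its volume is within a factor $e^{\Delta/2}$ of $Z_\theta$.
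Let $\mathcal T$ be the event $\hat v\ge e^{-2\Delta}Z_1$.
The guarantee of the algorithm gives
\begin{equation}\label{eq:distinguish}
\P_1(\mathcal T)-\P_{1+\delta}(\mathcal T)\ge\frac13-\frac6n .
\end{equation}

\paragraph{Aborting the algorithm.}
We maintain a list of \emph{centers}, initially empty.
When the algorithm queries a deep point whose direction is at distance more than $\eta$ from
all the centers, we add this direction to the list.
If the list reaches length $J$, we abort without answering the query.
By Equation \eqref{eq:assume} and Proposition \ref{prop:deep}, we abort with probability at
most $1/n$ under either value of $\theta$.

\paragraph{The aborted algorithm cannot distinguish them.}
Condition on the mask and on the random seed, whose joint law does not depend on $\theta$.
The aborted algorithm is now a finite decision tree.
The sets $H_x$, for the points $x\in B$ that appear in this tree, generate a finite partition
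of $\R^n$.
The numbers of points of $\mathcal C$ in the cells $A$ of this partition are independent
Poisson variables with means $\theta\mu(A)$.

A query outside $P\cap B$ is answered without looking at $\mathcal C$.
To answer a query $x\in P\cap B$, we reveal, one at a time, the counts of those cells
contained in $H_x$ that have not yet been revealed.
The revealed counts determine the whole run.
All the deep queries that are answered have directions within distance $\eta$ of a list of at
most $J-1$ centers.
By Lemma \ref{lemma:exposure}, in every run the revealed cells have total $\mu$-measure at most
\[
(J-1)\,k\,e^{144\ell^{3/4}}+n^{-4}\ \le\ \frac{k^2}{10^4\Delta^2}+n^{-4}.
\]
By the chain rule and Equation \eqref{eq:kl}, the relative entropy between the laws of the
revealed counts under $\theta=1+\delta$ and under $\theta=1$ is at most
\[
\delta^2\Big(\frac{k^2}{10^4\Delta^2}+n^{-4}\Big)\le\frac{64}{10^4}+n^{-4}\le\frac1{100}.
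\]
By Pinsker's inequality, these laws are within total variation distance $1/10$.
We now average over the mask and the seed, and add the probabilities of aborting, to get
\[
\P_1(\mathcal T)-\P_{1+\delta}(\mathcal T)\le\frac1{10}+\frac2n .
\]
This contradicts Equation \eqref{eq:distinguish}.

Hence Equation \eqref{eq:assume} is false.
Since $J\ge\frac12(1+n/\Delta^2)e^{-145\ell^{3/4}}$, we conclude that
\[
N\ge\Big(n^2+\frac{n^3}{\Delta^2}\Big)e^{-309\ell^{3/4}} . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
Run the algorithm on $K_1$.
By Lemma \ref{lemma:volume}, with probability at least $1-3/n$ this body is well-rounded and
has volume at least $\frac12e^{-6k}\vol(B)$.
Fix such a body.
A uniform point of it has norm less than $r$ with probability at most $2e^{6k-n/\ell^2}$.
By Equation \eqref{eq:cap}, the directions of two independent uniform points are within
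distance $\eta$ with probability at most $4e^{6k-n/8}$.
Hence, with probability $1-o(1)$, $J$ independent uniform points are all deep and have
$\eta$-separated directions.

It follows that the output of the algorithm has this property with probability at least
$\frac12-o(1)$.
Let the algorithm finish by querying its $J$ output points.
Proposition \ref{prop:deep} then forces $N+J>Jn^2e^{-163\ell^{3/4}}$, which proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK}
D.~Applegate and R.~Kannan.
Sampling and integration of near log-concave functions.
In \emph{STOC}, 1991.

\bibitem{BF}
I.~B\'ar\'any and Z.~F\"uredi.
Computing the volume is difficult.
\emph{Discrete \& Computational Geometry}, 2, 1987.

\bibitem{CDNSW}
X.~Chen, A.~De, S.~Nadimpalli, R.~A. Servedio, and E.~Waingarten.
Lower bounds for convexity testing.
In \emph{SODA}, 2025.

\bibitem{CV}
B.~Cousins and S.~Vempala.
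Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume.
\emph{SIAM Journal on Computing}, 47(3), 2018.

\bibitem{DFK}
M.~Dyer, A.~Frieze, and R.~Kannan.
A random polynomial-time algorithm for approximating the volume of convex bodies.
\emph{Journal of the ACM}, 38(1), 1991.

\bibitem{Eldan}
R.~Eldan.
A polynomial number of random points does not determine the volume of a convex body.
\emph{Discrete \& Computational Geometry}, 46, 2011.

\bibitem{Elekes}
G.~Elekes.
A geometric inequality and the complexity of computing volume.
\emph{Discrete \& Computational Geometry}, 1, 1986.

\bibitem{JLLV}
H.~Jia, A.~Laddha, Y.~T. Lee, and S.~Vempala.
Reducing isotropy and volume to KLS: faster rounding and volume algorithms.
arXiv:2008.02146, revised version. Preliminary version in \emph{STOC}, 2021.

\bibitem{KLS}
R.~Kannan, L.~Lov\'asz, and M.~Simonovits.
Random walks and an $O^*(n^5)$ volume algorithm for convex bodies.
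\emph{Random Structures \& Algorithms}, 11(1), 1997.

\bibitem{KL}
B.~Klartag and J.~Lehec.
Bourgain's slicing problem and KLS isoperimetry up to polylog.
\emph{Geometric and Functional Analysis}, 32, 2022.

\bibitem{LST}
J.~Langford and J.~Shawe-Taylor.
PAC-Bayes \& margins.
In \emph{NIPS}, 2002.

\bibitem{Ledoux}
M.~Ledoux.
\emph{The Concentration of Measure Phenomenon}.
American Mathematical Society, 2001.

\bibitem{LS}
L.~Lov\'asz and M.~Simonovits.
Random walks in a convex body and an improved volume algorithm.
\emph{Random Structures \& Algorithms}, 4(4), 1993.

\bibitem{LV}
L.~Lov\'asz and S.~Vempala.
Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm.
\emph{Journal of Computer and System Sciences}, 72(2), 2006.

\bibitem{McAllester}
D.~A. McAllester.
Some PAC-Bayesian theorems.
\emph{Machine Learning}, 37, 1999.

\bibitem{Nazarov}
F.~Nazarov.
On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure.
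In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Mathematics 1807, 2003.

\bibitem{RV}
L.~Rademacher and S.~Vempala.
Dispersion of mass and the complexity of randomized geometric algorithms.
\emph{Advances in Mathematics}, 219(3), 2008.

\end{thebibliography}

\end{document}
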